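\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\def\N{\mathbb{N}}
\def\R{\mathbb{R}}
\def\U{\mathbb{U}}
\def\Reg{\mathcal{R}}
\def\x{\times}
\def\but{\setminus}
\def\eps{\varepsilon}
\def\phi{\varphi}
\renewcommand{\:}{\colon}
\renewcommand{\thepart}{\Roman{part}}
\renewcommand{\partname}{Chapter}

\begin{document}
\title{The Urysohn space is bi-Lipschitz homeomorphic to $C[0,1]$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We compare the two classical universal separable metric spaces, the Urysohn
space $\U$ and the Banach space $C[0,1]$, in the Lipschitz category, and prove
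the following.

1) $\U$ and $C[0,1]$ are bi-Lipschitz homeomorphic.

2) If $Y$ is a complete separable finitely injective metric space, then
$Y\x C[0,1]$ is bi-Lipschitz homeomorphic to $C[0,1]$.

3) All separable $L_1$-preduals with non-separable dual are bi-Lipschitz
homeomorphic to each other. This applies to $C[0,1]$ and the Gurari\u\i\ space,
so $C[0,1]$ is determined neither by its uniform structure nor by its Lipschitz
structure.
\end{abstract}

\maketitle

\section{INTRODUCTION}

Two complete separable metric spaces have long been known to contain isometric
copies of all the others. One is the function space $C[0,1]$, by the
Banach--Mazur theorem. The other is the Urysohn space $\U$ \cite{Ur}, the only
such space in which every isometry between finite subsets extends to a
self-isometry. How they compare depends on the category.

\begin{itemize}
\item Topologically they are the same. Both are homeomorphic to $l_2$, by the
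theorems of Kadec and of Uspenskij \cite{Us}.

\item Isometrically they are far apart. A self-isometry of a normed space that
fixes two points fixes their algebraic midpoint. In $\U$ the self-isometries
that fix two points permute their infinitely many metric midpoints transitively.

\item In the uniform and Lipschitz categories, universality and extension
properties do not decide the matter. The space $c_0$ contains a bi-Lipschitz
copy of every separable metric space \cite{Ah} and, like $C[0,1]$, is an
absolute Lipschitz retract \cite{Li2}. Yet $c_0$ is not uniformly homeomorphic
to $C[0,1]$ \cite{JLS}.
\end{itemize}

Function spaces with the sup metric are the basic examples in Melikhov's theory
of uniform ANRs \cite{Me}, which is the starting point of this paper. We
identify the Lipschitz type, and hence the uniform type, of the most familiar
one. We write $X\approx Y$ if there is a bijection $X\to Y$ that is Lipschitz
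in both directions. All Banach spaces are real.

\subsection{The Urysohn metric (Chapter I)}

\begin{theorem}\label{main}
$C[0,1]\approx\U$. In other words, there are a constant $M$ and a metric $\rho$
on $C[0,1]$ such that $\|x-y\|\le\rho(x,y)\le M\|x-y\|$ and $(C[0,1],\rho)$ is
isometric to $\U$.
\end{theorem}

To our knowledge it was not known whether $\U$ is even uniformly homeomorphic
to a Banach space.

The metric is built one point at a time, by the back-and-forth method of
Urysohn and Kat\v etov \cite{Ur}, \cite{Kat}. (Kubi\'s and Rubin \cite{KR} used
this method to extend bi-Lipschitz maps within $\U$.) Points of the first kind
realize prescribed $\rho$-distances; they are obtained from the two extreme
McShane extensions. Points of the second kind are prescribed functions, for
which we get to choose the $\rho$-distances.

The difficulty is to keep $M$ fixed through infinitely many steps. A point of
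the first kind may be forced to lie at the center of a cluster of earlier
points. Convexity of the norm then draws it towards a distant point, from which
$\rho$ requires it to move away. We show that near any point and on any scale,
one of two things happens. Either points of the first kind have made enough
progress in new coordinates to cover this loss, or a stretch of points of the
second kind has left enough room to avoid it.

\subsection{Lipschitz factors (Chapter II)}

A nonempty metric space $Y$ is \emph{finitely injective} if finitely many closed
balls $B(y_i,r_i)$ have a common point whenever $d(y_i,y_j)\le r_i+r_j$ for all
$i,j$. Examples include intervals, complete $\R$-trees and all injective metric
spaces. A Banach space is finitely injective if and only if it is an
\emph{$L_1$-predual}, that is, its dual is isometric to some $L_1(\mu)$
\cite{Li1}.

\begin{theorem}\label{factor}
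If $Y$ is a complete separable finitely injective metric space, then
$Y\x C[0,1]\approx C[0,1]$.
\end{theorem}

This is a Lipschitz counterpart, for finitely injective spaces, of
Toru\'nczyk's theorem that complete separable ARs are topological factors of
$l_2$ \cite{To}. It shows, for instance, that $C[0,1]$ is bi-Lipschitz
homeomorphic to a closed half-space of itself.

\begin{theorem}\label{preduals}
A separable $L_1$-predual is bi-Lipschitz homeomorphic to $C[0,1]$ if and only
if its dual is non-separable. In particular, the Gurari\u\i\ space is
bi-Lipschitz homeomorphic to $C[0,1]$.
\end{theorem}

The Gurari\u\i\ space is not isomorphic to a complemented subspace of any
$C(K)$ \cite{BL}. Thus $C[0,1]$ is not determined by its Lipschitz structure,
in contrast to $c_0$ \cite{GKL}. Separable Banach spaces that are bi-Lipschitz
homeomorphic but not isomorphic were found only recently, by special
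constructions \cite{O1}; see also \cite{O2}, \cite{Ta}. Theorem \ref{preduals}
gives such a pair among the classical spaces, and its proof does not use those
constructions.

We finish with a short example that answers a question recorded in \cite{Me}:
not every ANR is homeomorphic to a Lipschitz ANR.

\part{THE URYSOHN METRIC}

\section{Preliminaries}

\subsection{Kat\v etov functions}\label{katetov}
A function $\kappa$ on a metric space $(F,\rho)$ is \emph{Kat\v etov} if
\[|\kappa(a)-\kappa(b)|\le\rho(a,b)\le\kappa(a)+\kappa(b)\]
for all $a,b\in F$. A point $x$ of a larger space \emph{realizes} $\kappa$ if
$\rho(x,\cdot)=\kappa$ on $F$. A positive Kat\v etov function on a finite subset
$A\subset F$ extends to one on $F$, namely
$\min_{a\in A}(\kappa(a)+\rho(a,\cdot))$. The space $\U$ realizes every
Kat\v etov function on each of its finite subsets. Conversely, a complete
separable metric space in which these functions are realized up to arbitrarily
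small errors is isometric to $\U$ (see \cite{Mel}).

\begin{lemma}\label{criterion}
Let $(X,d)$ be a complete separable metric space and $X_0$ a dense subset. Let
$\mathcal H$ be a nonempty family of nonempty finite subsets $F\subset X_0$,
each with a metric $\rho$ and possibly with additional structure, such that
$c\,d\le\rho\le Cd$ for fixed $c,C>0$. Suppose that each member of $\mathcal H$
extends within $\mathcal H$, without changing its distances,

(a) by a point that realizes any given positive Kat\v etov function;

(b) by any given point of $X_0\but F$.

\noindent Then $X\approx\U$.
\end{lemma}

\begin{proof}
Build a chain $F_0\subset F_1\subset\dots$ in $\mathcal H$ that carries out
countably many tasks: include each point of a countable dense subset of $X_0$;
and for each $n$, realize each member of a countable dense set of positive
Kat\v etov functions on $F_n$. The metric $\rho$ on $\bigcup F_n$ extends by
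continuity to a complete metric on $X$ with $c\,d\le\rho\le Cd$. In this metric
all Kat\v etov functions on finite subsets are approximately realized.
\end{proof}

\subsection{The function space}
Let $Q=[0,1]^\N$. For the rest of this chapter $X=C_0(\N\x Q)$ and
$d(x,y)=\|x-y\|$. By Milutin's theorem and the isomorphism
$c_0(C[0,1])\cong C[0,1]$, the Banach space $X$ is isomorphic to $C[0,1]$.

Let $X_0\subset X$ be the dense subspace of functions $x(i,q)$ that vanish for
all large $i$ and depend on only finitely many coordinates of $q$. Let
$\Phi\subset X^*$ consist of $0$, the evaluation functionals and their
negatives. Then $\Phi$ is weak* compact and $\|x\|=\max_{\phi\in\Phi}\phi(x)$.

\begin{lemma}\label{splitting}
Let $F\subset X_0$ be finite and nonempty, and let $\kappa\:F\to(0,\infty)$
satisfy $d(a,b)\le\kappa(a)+\kappa(b)$. Then there is an $x\in X_0\but F$ with
$d(x,\cdot)\le\kappa$ on $F$ and with the following property. If $\phi\in\Phi$
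and $t\in\R$ satisfy $|t-\phi(b)|\le\kappa(b)$ for all $b\in F$, then some
$\psi\in\Phi$ agrees with $\phi$ on $F$ and has $\psi(x)=t$.
\end{lemma}

\begin{proof}
Choose $N$ so that all members of $F$ vanish for $i\ge N$ and do not depend on
$q_N$. The functions $x^-=\max_b(b-\kappa(b))$ and $x^+=\min_b(b+\kappa(b))$
satisfy $x^-\le x^+$. Let $x=(1-q_N)x^-+q_Nx^+$ for $i\le N$, and $x=0$ for
$i>N$. Clearly $d(x,b)\le\kappa(b)$.

If $\phi$ is the evaluation at $(i,q)$ with $i\le N$, we obtain $\psi$ by
changing $q_N$. If $\phi$ vanishes on $F$, we first replace it by an evaluation
at some $(N,q)$. Negatives are handled by symmetry. Taking $\phi=0$ and
$t=\min\kappa$ shows that $x\notin F$.
\end{proof}

\subsection{Constants}
We make no attempt to keep the constants small. Let
\[\eps=10^{-2},\quad m=10^4,\quad \Omega=1000^m,\quad
\lambda=\frac{\eps}{1000\,\Omega},\quad \eta=\frac\lambda{10},\quad
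K=\frac{10\,\Omega}{\eps},\quad L=\frac{K+1}\eta.\]
In particular $1/L\le\eta\le\lambda$. For $R>0$ let
\[p_R(t)=\eps R+\max(\lambda t,\,t-R).\]
For $a>0$ and $t\ge0$ we have $t\le27\max(a,t-26a)$, and it follows that
\begin{equation}\label{profile}
\max(a,\,t-26a)\ge p_{28a}(t)+a/10.
\end{equation}

\section{Histories}

\subsection{Steep and flat points}
A \emph{history} consists of distinct points $x_0,\dots,x_n\in X_0$ and a metric
$\rho\ge d$ on the set of these points. We write $F_j=\{x_0,\dots,x_j\}$, and
call $x_i$ \emph{older} than $x_j$ (and $x_j$ \emph{younger} than $x_i$) if
$i<j$. Each $x_j$ with $j\ge1$ is declared either \emph{steep} or \emph{flat},
and the corresponding condition below must hold.

\begin{itemize}
\item[(S)] Let $x_j$ be steep. If $\phi\in\Phi$ and $t\in\R$ satisfy
$|t-\phi(b)|\le\rho(x_j,b)$ for all $b\in F_{j-1}$, then some $\psi\in\Phi$
agrees with $\phi$ on $F_{j-1}$ and has $\psi(x_j)=t$.

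\item[(F)] Let $x_j$ be flat. For each $y\in F_{j-1}$ there is a $b\in F_{j-1}$
such that
\[\rho(x_j,y)=\rho(x_j,b)+\rho(b,y)\quad\text{and}\quad
d(x_j,b)\le\eta\,\rho(x_j,b).\]
We call such a $b$ a \emph{step from $x_j$ towards $y$}.
\end{itemize}

We say that a function $f\:F_n\to\R$ \emph{descends through} $x_j$, where
$j\ge1$, if
\begin{itemize}
\item $x_j$ is steep and $f(b)\le f(x_j)+\rho(x_j,b)$ for \emph{all}
$b\in F_{j-1}$; or
\item $x_j$ is flat and $f(b)+d(x_j,b)\le f(x_j)$ for \emph{some}
$b\in F_{j-1}$.
\end{itemize}

\subsection{Routes}
A \emph{route towards $y$} is a sequence $b_0,\dots,b_k$ in $F_n$, with
$k\ge0$, such that for each $i<k$ the point $b_i$ is younger than both $y$ and
$b_{i+1}$, and $b_{i+1}$ is a step from $b_i$ towards $y$ whenever $b_i$ is
flat. Its \emph{steep length} $\sigma$ and \emph{flat length} $\theta$ are the
sums of $\rho(b_i,b_{i+1})$ over the steep and over the flat $b_i$,
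respectively. By the definitions,
\begin{equation}\label{route}
\begin{gathered}
d(b_0,b_k)\le\sigma+\eta\theta,\qquad \rho(b_0,b_k)\le\sigma+\theta,\\
\rho(b_k,y)\le\rho(b_0,y)+\sigma-\theta.
\end{gathered}
\end{equation}

\subsection{Height functionals}

\begin{lemma}\label{height}
For each $\tau\le n$ there is a $\phi\in\Phi$, vanishing on $F_\tau$, such that
each steep $u\notin F_\tau$ has an older point $b$ with
$\phi(u)=\phi(b)+\rho(u,b)$. Moreover, for all $u\in F_n$,
\[-\eta\,\rho(u,F_\tau)\le\phi(u)\le d(u,F_\tau).\]
\end{lemma}

We call $\phi$ a \emph{height functional} for $\tau$.

\begin{proof}
Start with $\phi=0$ and go through the steep points $x_j$, $j>\tau$, in order.
At each of them apply (S) with $t=\min_{b\in F_{j-1}}(\phi(b)+\rho(x_j,b))$ and
replace $\phi$ by $\psi$. This does not change the values at older points.

The upper bound holds since $\|\phi\|\le1$. For the lower bound let
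$h=\rho(\cdot,F_\tau)$. It suffices to find, for each $u\notin F_\tau$, an older
$b$ with $\phi(b)+\eta h(b)\le\phi(u)+\eta h(u)$. If $u$ is steep, take the $b$
of the first assertion. If $u$ is flat, take a step towards a $\rho$-nearest
point of $F_\tau$.
\end{proof}

\subsection{Envelopes}
The next lemma is useful when $w$ is far from $F_\tau$ in the metric $\rho$ but
close to it in the norm. It then provides a descending function that is small
on a large $\rho$-ball about $w$.

\begin{lemma}\label{envelope}
Let $\tau\le n$, $z\in F_\tau$ and $A>0$, and write $h=\rho(\cdot,F_\tau)$.
There is a function $e\:F_n\to[0,\infty)$ such that

(a) $e$ descends through each point outside $F_\tau$;

(b) $e\ge d(z,\cdot)$ on $F_\tau$;

(c) $e\ge d(z,\cdot)-A$ on $F_n$; and if $\rho\le Ld$ on $F_n$, then also
$e\ge\rho(z,\cdot)/L$;

(d) for all $u,w\in F_n$ with $h(w)\le A$,
\[e(u)\le5d(w,z)+4\eta h(w)
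+\max\big(\lambda\rho(u,w),\ \rho(u,w)-(1-\lambda)h(w)\big).\]
\end{lemma}

\begin{proof}
Let $\phi$ be a height functional for $\tau$, and let $\bar h=\min(h,A)$. Put
\begin{align*}
N(w)&=4\big(\phi(w)+\eta h(w)\big)+d(w,z),\\
G(u,w)&=\max\big(\lambda\rho(u,w),\ \rho(u,w)-(1-\lambda)\bar h(w)\big),\\
e(u)&=\min_{w\in F_n}\big(N(w)+G(u,w)\big).
\end{align*}
By Lemma \ref{height}, $d(w,z)\le N(w)\le5d(w,z)+4\eta h(w)$. This gives (d).
It also gives (c), because $G(u,w)\ge d(u,w)-A$ and $G(u,w)\ge\rho(u,w)/L$.
Note that $e(z)=0$.

Fix $u$, and let $w$ be the oldest point at which the minimum is attained. We
claim that $w\in F_\tau$ or $w$ is not younger than $u$. Suppose otherwise.

If $w$ is steep, take an older $b$ with $\phi(w)=\phi(b)+k$, where
$k=\rho(w,b)$. Then
\[N(b)\le N(w)-(3-4\eta)k\quad\text{and}\quad G(u,b)\le G(u,w)+2k.\]
If $w$ is flat, let $b$ be a step from $w$ towards $u$, and let $k=\rho(w,b)$.
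Then $d(w,b)\le\eta k$, $\rho(u,b)=\rho(u,w)-k$ and $\bar h(b)\ge\bar h(w)-k$.
Hence
\[N(b)\le N(w)+9\eta k\quad\text{and}\quad G(u,b)\le G(u,w)-\lambda k.\]
In either case the minimum is also attained at the older point $b$. This
contradiction proves the claim.

If $u\in F_\tau$, then $w\in F_\tau$ by the claim, so
$e(u)=d(w,z)+\rho(u,w)\ge d(u,z)$. This proves (b).

The function $e$ is $1$-Lipschitz for $\rho$, so it descends through all steep
points. Let $u\notin F_\tau$ be flat. If $w=u$, then
$e(u)=N(u)\ge e(z)+d(u,z)$. Otherwise $w$ is older than $u$, and a step $b$ from
$u$ towards $w$ satisfies
\[e(b)\le N(w)+G(b,w)\le e(u)-\lambda\rho(u,b)\le e(u)-d(u,b).\]
This proves (a).
\end{proof}

\section{Barriers}

\subsection{Definition}
A \emph{barrier} on $F_j$ is a pair $(f,c)$, where $f\:F_j\to\R$ and $c$ is a
point of the history. For $\phi\in\Phi$ let
\[[f,\phi]=\min_{b\in F_j}\big(\phi(b)+f(b)\big).\]
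Thus $[f,\phi]\ge a$ means that $\phi\ge a-f$ on $F_j$. We say that $(f,c)$
\emph{dominates} $(g,c')$ if
\[[f,\phi]\ge[g,\phi]+\rho(c,c')/L\qquad\text{for all }\phi\in\Phi.\]
This relation is transitive, and it holds whenever $f\ge g+\rho(c,c')/L$.

The \emph{cone} at $c\in F_j$ is the barrier $(\rho(c,\cdot),c)$. It satisfies
$[\rho(c,\cdot),\phi]=\phi(c)$. Hence $(f,c)$ dominates the cone at $c$ whenever
$f\ge d(c,\cdot)$.

A barrier $(f,c)$ on $F_j$ is \emph{admissible} if $c\in F_j$ and
\begin{itemize}
\item[(A1)] $f\ge\rho(c,\cdot)/L$;
\item[(A2)] $f\ge d(c,\cdot)-K\min f$.
\end{itemize}
The restriction of an admissible barrier to any $F_i$ that contains $c$ is
admissible.

\subsection{Regular barriers}
We define sets $\Reg_j$ of \emph{regular} barriers on $F_j$ by induction. An
admissible barrier $(f,c)$ on $F_j$ belongs to $\Reg_j$ if either
\begin{itemize}
\item[(i)] it is the cone at $x_j$, and $j=0$ or $x_j$ is flat; or
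\item[(ii)] $j\ge1$, $f$ descends through $x_j$, and $(f|_{F_{j-1}},c)$
dominates a member of $\Reg_{j-1}$.
\end{itemize}
The set $\Reg_j$ depends only on the part of the history up to $x_j$. A barrier
on $F_j$ is \emph{controlled} if it dominates a member of $\Reg_j$. Repeated use
of (ii) gives

\begin{lemma}\label{descent}
Let $(f,c)$ be an admissible barrier on $F_n$, and let $j\le n$. Suppose that
$f$ descends through each point outside $F_j$, that $c$ is not younger than
$x_{j+1}$ if $j<n$, and that $(f|_{F_j},c)$ is controlled. Then $(f,c)$ is
controlled.
\end{lemma}

\subsection{Separation}
For a barrier $(g,c)$ and a point $x\in X$ let
\[\delta(g,x)=\max_{\phi\in\Phi}\big([g,\phi]-\phi(x)\big).\]
We call a history \emph{good} if for each flat point $x_j$,
\begin{equation}\label{good}
\rho(x_j,c)\le L\,\delta(g,x_j)\qquad\text{for all }(g,c)\in\Reg_{j-1}.
\end{equation}
Initial segments of a good history are good.

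\begin{lemma}\label{separation}
In a good history, let $(f,c)$ and $(f',c')$ be controlled barriers on $F_n$.
Then there is a $\phi\in\Phi$ such that
\[[f,\phi]+[f',-\phi]\ge\rho(c,c')/L.\]
\end{lemma}

\begin{proof}
By the triangle inequality, the assertion for two barriers passes to any two
barriers that dominate them. So we may assume that both are regular. We use
induction on $n$, the case $n=0$ being trivial. If both barriers are of type
(ii), the inductive hypothesis gives a $\phi\in\Phi$ and numbers $a,a'$ with
$a+a'=\rho(c,c')/L$ such that
\begin{equation}\label{between}
a-f\le\phi\le f'-a'\qquad\text{on }F_{n-1}.
\end{equation}

Suppose that $x_n$ is steep. Then both barriers are of type (ii). The interval
$I=[a-f(x_n),\,f'(x_n)-a']$ is nonempty by (A1). The interval $J$ of all $t$
with $|t-\phi(b)|\le\rho(x_n,b)$ for all $b\in F_{n-1}$ is nonempty too, since
$d\le\rho$. By \eqref{between} and since $f$ and $f'$ descend through $x_n$,
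\[a-f(x_n)\le\phi(b)+\rho(x_n,b)\quad\text{and}\quad
f'(x_n)-a'\ge\phi(b)-\rho(x_n,b)\]
for all $b\in F_{n-1}$. So there is a $t\in I\cap J$. The functional $\psi$ given
by (S) satisfies \eqref{between} on all of $F_n$, as required.

Suppose that $x_n$ is flat. If $(f,c)$ is of type (ii), then
$[f,\phi]=[f|_{F_{n-1}},\phi]$ for every $\phi\in\Phi$, because $f$ descends
through $x_n$. This settles the case where both barriers are of type (ii). If
both are of type (i), take $\phi=0$. It remains, by symmetry, to treat the case
where $(f',c')$ is the cone at $x_n$ and $(f|_{F_{n-1}},c)$ dominates some
$(g,c_1)\in\Reg_{n-1}$. Let $\phi$ attain $\delta(g,x_n)$. Then by \eqref{good},
\[[f,\phi]+[f',-\phi]\ge\rho(c,c_1)/L+[g,\phi]-\phi(x_n)
\ge\rho(c,x_n)/L.\qedhere\]
\end{proof}

\section{Plateaus}

A \emph{plateau} is a barrier of the form $\big(p_R(\rho(v,\cdot)),v\big)$, where
$R>0$ and $v$ lies in the domain of the barrier. The following is the main step.

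\begin{proposition}\label{key}
In a good history, all cones and all plateaus on $F_n$ are controlled, and
$\rho\le Ld$ on $F_n$.
\end{proposition}

The proof occupies this section. We use induction on $n$, and so assume the
assertion on $F_j$ for all $j<n$.

\subsection{Long steps}

\begin{lemma}\label{long}
Let $y=x_j$ and $k=\rho(y,F_{j-1})$, with $k=\infty$ if $j=0$. Let $D,E\ge0$
satisfy $E\le\min(k/2,KD)$, and let
\[f=D+\max\big(\lambda\rho(y,\cdot),\ \rho(y,\cdot)-E\big).\]
Then $(f,y)$ is controlled on $F_n$.
\end{lemma}

\begin{proof}
The barrier is admissible. The function $f$ is $1$-Lipschitz for $\rho$, so it
descends through all steep points. It descends through each flat point younger
than $y$, as one sees by taking a step towards $y$.

Suppose that $j=0$ or $y$ is flat. By (F), each $b\in F_{j-1}$ satisfies
\[d(y,b)\le\rho(y,b)-(1-\eta)k\le f(b).\]
So $(f|_{F_j},y)$ dominates the cone at $y$, which lies in $\Reg_j$. Now apply
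Lemma \ref{descent}.

Suppose that $y$ is steep. Choose $b_0\in F_{j-1}$ with $\rho(y,b_0)=k$. On
$F_{j-1}$ we have
\[f\ge\rho(y,\cdot)-k/2\ge\max\big(k/2,\ \rho(b_0,\cdot)-3k/2\big)
\ge p_{14k}(\rho(b_0,\cdot))+k/L,\]
by \eqref{profile} with $a=k/2$. So $(f|_{F_{j-1}},y)$ dominates a plateau on
$F_{j-1}$, which is controlled by the inductive hypothesis. Again Lemma
\ref{descent} applies.
\end{proof}

With $D=E=0$, Lemma \ref{long} shows that all cones on $F_n$ are controlled.
Lemma \ref{separation}, applied to two cones, now gives $\rho\le Ld$ on $F_n$.
It remains to treat plateaus.

\subsection{Scales}
Fix $v\in F_n$ and $R>0$, and let $P=p_R(\rho(v,\cdot))$. Put $H_i=1000^iR$ and
$H=H_m$. By the choice of the constants,
\[\lambda H=\eps R/1000\qquad\text{and}\qquad K\cdot\eps R/2=5H.\]
For $1\le i\le m$ let $y_i=x_{\tau_i}$ be the oldest point with
$\rho(v,y_i)\le H_i$. Then $\rho(v,F_{\tau_i})=\rho(v,y_i)$.

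Suppose first that $\rho(v,y_i)\le H_i/10$ for some $i$. Then all points older
than $y_i$ are at $\rho$-distance at least $9H_i/10$ from it. So Lemma
\ref{long} applies with $y=y_i$, $D=\eps R/2$ and $E=R+\rho(v,y_i)\le H_i/5$.
Its function $f$ satisfies
\[P\ge f+\eps R/2-\lambda H\ge f+\rho(v,y_i)/L.\]
Hence $(P,v)$ is controlled.

From now on we assume that $H_i/10<\rho(v,y_i)\le H_i$ for all $i$. Then
$n>\tau_1>\dots>\tau_m$. We distinguish two cases according to the size of
\[g=d(v,F_{\tau_m}).\]

\subsection{The case $g<4R$}
Here we find a stretch that consists almost entirely of flat steps, and reduce
the plateau to a cone at its older end.

Let $\phi$ be a height functional for $\tau_m$, and let $u_0=v$. Given
$u_{i-1}$, follow a route towards $y_i$ until it first enters $F_{\tau_i}$, at
a point $u_i$. In doing so, leave each steep point $u$ for a point $b$ with
$\phi(b)=\phi(u)-\rho(u,b)$. Let $\sigma_i$ and $\theta_i$ be the steep and flat
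lengths of this route, and let $\sigma=\sum\sigma_i$ and $\theta=\sum\theta_i$.
Then
\[0=\phi(u_m)\le\phi(v)-\sigma+\eta\theta\le4R-\sigma+\eta\theta.\]
By the last inequality in \eqref{route},
$\rho(v,u_i)+\theta_i\le\rho(v,u_{i-1})+2H_i+\sigma_i$. Summing, we get
\[\rho(v,u_i)+\theta_1+\dots+\theta_i\le3H_i+\sigma.\]
In particular $\theta\le3H+\sigma$. It follows that $\sigma\le5R$, and then that
$\theta\le4H$ and $\rho(v,u_i)\le4H_i$ for $0\le i\le m$.

Choose $i\ge1$ with $\sigma_i\le5R/m=\eps R/20$. Let $w=u_{i-1}$, $z=u_i$ and
$h=\rho(\cdot,F_{\tau_i})$. Then
\[d(w,z)\le\eps R/20+4\eta H\qquad\text{and}\qquad 96H_{i-1}\le h(w)\le2H.\]
In particular $(1-\lambda)h(w)\ge R+\rho(v,w)$. Let $e$ be given by Lemma
\ref{envelope} for $\tau_i$, $z$ and $A=2H$. By part (d) of that lemma, for all
$u\in F_n$,
\[e(u)\le\eps R/4+4\lambda H
+\max\big(\lambda\rho(v,u),\ \rho(v,u)-R\big).\]
Let $f=e+\eps R/2$. Since $\rho(v,z)/L\le4H/L\le\lambda H$, we obtain
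$P\ge f+\rho(v,z)/L$. So $(P,v)$ dominates $(f,z)$.

The barrier $(f,z)$ is admissible by part (c) of Lemma \ref{envelope}. By part
(b), its restriction to $F_{\tau_i}$ dominates the cone at $z$, and so is
controlled. By part (a) and Lemma \ref{descent}, $(f,z)$ is controlled. Hence
so is $(P,v)$.

\subsection{The case $g\ge4R$}
Here we reduce the plateau to a larger plateau at an older point. Write
$y=y_m$, $\tau=\tau_m$ and $h=\rho(v,y)=\rho(v,F_\tau)\le H$.

We first bound the norm distances from $y$. Choose $z\in F_\tau$ with
$d(v,z)=g$, and apply Lemma \ref{envelope}(b,d) with $A=H$ and $w=v$. For
$b\in F_\tau$ we have $\rho(v,b)\ge h$, and so we get
$d(z,b)\le5g+2\lambda H+\rho(v,b)-h$. Adding to this its special case $b=y$, we
obtain
\begin{equation}\label{slack}
d(y,b)\le10g+4\lambda H+\rho(v,b)-h\qquad\text{for all }b\in F_\tau.
\end{equation}

Now for $b\in F_n$ let
\[f(b)=\min\big(P(u)+\sigma-\eta\theta\big)-h/L,\]
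where the minimum is over all $u\in F_n$ and all routes towards $y$ from $u$ to
$b$, and $\sigma,\theta$ are the steep and flat lengths of the route. Trivial
routes show that $P\ge f+h/L$, so $(P,v)$ dominates $(f,y)$. By prolonging an
optimal route by one point, we see that $f$ descends through each point outside
$F_\tau$. In view of Lemma \ref{descent} it remains to check that $(f,y)$ is
admissible and that its restriction to $F_\tau$ is controlled.

Fix $b$ and an optimal route from $u$ to $b$. Let $\ell=\rho(v,u)+\sigma$. By
\eqref{route} and since $P(u)\ge\rho(v,u)-R$, we have
\begin{equation}\label{cost}
\rho(y,b)\le\ell+h-\theta\qquad\text{and}\qquad
f(b)\ge\ell-\eta\theta-R-\eta H.
\end{equation}
Hence $f(b)\ge\rho(y,b)-3H$. Using $P(u)\ge\eps R+\eta\rho(v,u)$ instead, we get
\[f(b)\ge\eps R+\eta(\ell-\theta)-\eta H\ge\eps R/2+\rho(y,b)/L.\]
These two estimates show that $(f,y)$ is admissible.

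Now let $b\in F_\tau$. Then $g\le d(v,b)\le\ell+\eta\theta$ by \eqref{route}, and
$\theta\le\ell+H$ by \eqref{cost}. Since $R\le g/4$ and $\eta H\le10^{-6}g$,
\[f(b)\ge(1-\eta)\ell-R-2\eta H
\ge\frac{1-\eta}{1+\eta}(g-\eta H)-R-2\eta H\ge g/2.\]
Let $P'=p_{14g}(\rho(y,\cdot))$ on $F_\tau$. There are two possibilities.

If $\theta\ge h-12g$, then \eqref{cost} gives
\[f(b)\ge\rho(y,b)-h+(1-\eta)\theta-R-\eta H\ge\rho(y,b)-13g.\]
So $f(b)\ge P'(b)$, by \eqref{profile} with $a=g/2$.

If $\theta<h-12g$, then $\rho(v,b)\le\ell+\theta<\ell+h-12g$. So \eqref{slack}
gives $d(y,b)\le\ell-2g+4\lambda H$, and by \eqref{cost},
\[f(b)\ge\ell-R-2\eta H\ge d(y,b)+g\ge d(y,b)+P'(y).\]

In either case $\phi(b)+f(b)\ge[P',\phi]$ for every $\phi\in\Phi$. Thus
$(f|_{F_\tau},y)$ dominates the plateau $(P',y)$, which is controlled by the
inductive hypothesis. This completes the proof of Proposition \ref{key}. \qed

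\section{The construction}

\subsection{Adding a point}

\begin{lemma}\label{adding}
Let $x_0,\dots,x_n$ be a good history.

(a) It extends to a good history by a steep point that realizes any given
positive Kat\v etov function on $(F_n,\rho)$.

(b) It extends to a good history by any given $x\in X_0\but F_n$, as a flat
point.
\end{lemma}

\begin{proof}[Proof. (a)]
This follows from Lemma \ref{splitting}, since $d\le\rho$.
\end{proof}

\begin{proof}[(b)]
For $c\in F_n$ let
\[\ell(c)=L\inf\{\delta(g,x)\mid(g,c)\in\Reg_n\},\]
with $\inf\emptyset=\infty$. By Proposition \ref{key} the set $\Reg_n$ is
nonempty, so some $\ell(c)$ is less than $\infty$.

Let $(g,c)\in\Reg_n$. The functional $\phi=0$ shows that $\delta(g,x)\ge\min g$.
A functional with $\phi(c)-\phi(x)=d(x,c)$ shows, by (A2), that
$\delta(g,x)\ge d(x,c)-K\min g$. Hence $\delta(g,x)\ge d(x,c)/(K+1)$, and so
\begin{equation}\label{flatness}
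\ell(c)\ge d(x,c)/\eta.
\end{equation}
Given also $(g',c')\in\Reg_n$, let $\phi$ be as in Lemma \ref{separation}. Then
\[\delta(g,x)+\delta(g',x)\ge[g,\phi]-\phi(x)+[g',-\phi]+\phi(x)
\ge\rho(c,c')/L.\]
So $\ell(c)+\ell(c')\ge\rho(c,c')$. Therefore
\[\kappa(y)=\min_{c\in F_n}\big(\ell(c)+\rho(c,y)\big)\]
is a Kat\v etov function on $F_n$. By \eqref{flatness},
$\kappa\ge d(x,\cdot)>0$. We define $\rho(x,\cdot)=\kappa$.

Condition \eqref{good} holds since $\kappa\le\ell$. To check (F), let $c$ attain
the minimum for $\kappa(y)$. Then
$\ell(c)+\rho(c,y)=\kappa(y)\le\kappa(c)+\rho(c,y)$, so $\kappa(c)=\ell(c)$. By
\eqref{flatness}, $c$ is a step from $x$ towards $y$.
\end{proof}

\subsection{Proof of Theorem \ref{main}}
A single point of $X_0$ is a good history. Every good history satisfies
$d\le\rho\le Ld$, by Proposition \ref{key}. By Lemma \ref{adding}, the family of
good histories satisfies the hypotheses of Lemma \ref{criterion}. Hence
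$X\approx\U$, and so $C[0,1]\approx\U$. After rescaling, which does not change
the isometry type of $\U$, the metric has the form stated in the theorem. \qed

\part{LIPSCHITZ FACTORS}

\section{Finitely injective spaces}

\subsection{Factors of the Urysohn space}
Theorem \ref{factor} follows from Theorem \ref{main} and the next result, which
is much easier.

\begin{proposition}\label{U-factor}
If $Y$ is a complete separable finitely injective metric space, then
$\U\x Y\approx\U$.
\end{proposition}

\begin{proof}
Write points of $\U\x Y$ as $a=(u_a,y_a)$. Let $d_1(a,b)=d(u_a,u_b)$,
$d_2(a,b)=d(y_a,y_b)$ and $D=d_1+d_2$. We apply Lemma \ref{criterion} to
$(\U\x Y,D)$ and the family of all finite subsets $F$ with a metric $\rho$ such
that
\[\max(d_1,2d_2)\le\rho\le2D.\]
A given new point $x$ is added by setting
$\rho(x,a)=\min_{b\in F}(2D(x,b)+\rho(b,a))$. This is a Kat\v etov function of
$a$, and the inequalities are preserved.

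Let $\kappa$ be a positive Kat\v etov function on $(F,\rho)$. Since
$2d_2\le\rho$, there is a $y\in Y$ with $d(y,y_a)\le\kappa(a)/2$ for all
$a\in F$. Since $d_1\le\rho$, the function
$u_a\mapsto\min_b(\kappa(b)+d(u_b,u_a))$ is Kat\v etov on $\{u_a\mid a\in F\}$.
Let $u\in\U$ realize it, and let $x=(u,y)$. Then $\max(d_1,2d_2)(x,a)\le\kappa(a)$.
If $b$ attains the minimum for $a$, then
\[D(x,a)\ge\kappa(b)+d_1(b,a)+d_2(b,a)-\kappa(b)/2
\ge\big(\kappa(b)+\rho(b,a)\big)/2\ge\kappa(a)/2.\]
So $x\notin F$, and we may set $\rho(x,\cdot)=\kappa$.
\end{proof}

Since $C[0,1]$ is an absolute Lipschitz retract \cite{Li2}, and this property
passes to Lipschitz retracts, we obtain

\begin{corollary}\label{ALR}
Every complete separable finitely injective metric space is an absolute
Lipschitz retract. In particular, this holds for $\U$ and for every separable
$L_1$-predual.
\end{corollary}

\subsection{Preduals of $L_1$}

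\begin{proof}[Proof of Theorem \ref{preduals}]
Let $Y$ be a separable $L_1$-predual with non-separable dual. By a theorem of
Lazar and Lindenstrauss \cite{LL}, $Y$ has a complemented subspace isometric to
the space of continuous functions on the Cantor set. That space is isomorphic
to $C[0,1]$ and to its own square. So $Y$ is isomorphic to $Y\oplus C[0,1]$.
Since $Y$ is finitely injective \cite{Li1}, Theorem \ref{factor} gives
$Y\approx C[0,1]$. The Gurari\u\i\ space is a separable $L_1$-predual that
contains $l_1$, so its dual is non-separable.

The converse is known: if a Banach space has a separable dual, then so does
every Banach space that is a Lipschitz quotient of it \cite{BJLPS}.
\end{proof}

\begin{remark}
Every complete separable metric space $Y$ with $Y\x C[0,1]\approx C[0,1]$ is an
absolute Lipschitz retract. We do not know whether every separable absolute
Lipschitz retract is such a factor. Theorem \ref{factor} proves this for those
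that are bi-Lipschitz homeomorphic to finitely injective spaces.
\end{remark}

\section{Absolute retracts that are not Lipschitz retracts}

Every compact AR is a topological factor of $C[0,1]$ \cite{To}. But it need not
be a Lipschitz factor, whichever metric it is given. The following space is
Borsuk's example of the singularity of Peano \cite[Chapter VI]{Bo}. It answers
the question on Lipschitz ANRs that is recorded in \cite{Me} with a reference to
\cite{Ho}.

\begin{proposition}
There is a compact AR that is not homeomorphic to a Lipschitz ANR.
\end{proposition}

\begin{proof}
Let $J$ be a straight segment in the interior of the disk $D^2$, and let
$f\:J\to I^3$ be a continuous surjection onto the cube. The adjunction space
$Y=D^2\cup_fI^3$ is a compact AR (see \cite[V.9.1]{Bo}). Let $q\:D^2\to Y$ be the
natural map.

Suppose that $Y$, with some compatible metric, is a Lipschitz retract of its
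neighborhood in $l_\infty$. By retracting piecewise linear approximations of
$q$, we get Lipschitz maps $g\:D^2\to Y$ arbitrarily close to $q$. Choose one
such that $g|_{\partial D^2}$ is homotopic to $q|_{\partial D^2}$ in $Y\but I^3$.
The set $g(D^2)$ has Hausdorff dimension at most $2$, hence topological dimension
at most $2$. So it misses some $z\in I^3$, and $q_*[\partial D^2]=0$ in
$H_1(Y\but z)$.

Let $A=f^{-1}(z)$, which is nonempty. Then $[\partial D^2]\ne0$ in
$H_1(D^2\but A)$. Since $H_1(J\but A)=0$, this class remains nonzero in
$H_1(D^2\but A,\,J\but A)$. But $J\but A\subset D^2\but A$ is a closed
cofibration, so $q$ maps the latter group isomorphically onto
$H_1(Y\but z,\,I^3\but z)$. This is a contradiction.
\end{proof}

\end{document}
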